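# Oscillatory integrals in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every fixed dimension, $\int_S f e^{i\omega g}dx$ can be computed to $n$ bits in time polynomial in $n$, $\log\omega$, and the size and degree of the input. The domain, amplitude and phase are arbitrary bounded semi-algebraic data, and there is no hypothesis on stationary points. The dependence on the dimension is singly exponential. This gives a polynomial-time solution of the moment problem of Filon quadrature, a polylogarithmic bound on the total cost of solving the high-frequency screen scattering problem, and a singly exponential algorithm for volumes of semi-algebraic sets that is polynomial in the number of digits. The main step is a stability theorem for the differential equations that come from moment recurrences. It is derived from the Schwarz lemma of Hodge theory.

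## 1. Introduction

We study the cost of computing
$$I=\int_S f(x)\,e^{i\omega g(x)}\,dx,\qquad S\subset\mathbb R^d .$$
Ordinary quadrature needs about $|\omega|^d$ points. Filon methods replace $f$ by a polynomial, which leaves the *moments* $\int_S x^\beta e^{i\omega g}dx$ to be computed. Maierhofer, Iserles and Peake [MIP] call this the Achilles' heel of the method.

### Previous results

*One dimension.* Domínguez, Graham and Smyshlyaev [DGS] gave stable moment recurrences for linear phases. The paper [MIP] constructs recurrences for kernels that satisfy differential equations. It proves stability for $e^{i\omega x^2}$ up to index about $\omega$, and for algebraic singularities up to index $O(\sqrt\omega)$. For the Hankel kernel, the range of stability is found heuristically and numerically. Graded Filon rules [DGK] treat a fixed phase with stationary points. The steepest descent algorithm of Gibbs, Hewett and Huybrechs [GHH] treats general polynomial phases with coalescing stationary points, and its efficiency is demonstrated by experiments.

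*Higher dimensions.* The classical methods [DHI] require knowledge of the stationary and resonance points. The bivariate Levin method of Chen, Serkh and Bremer [CSB] allows stationary points, and its cost is reported to be essentially independent of $\omega$ in their absence. Crew and Feldbrugge [CF] use Gauss–Manin systems to obtain asymptotic approximations for tame Morse phases, which lose accuracy near caustics. I know of no proved cost bound that is polylogarithmic in frequency and accuracy, uniformly over polynomial phases, even on a square.

*Volumes.* The case $\omega=0$, $f=1$ is already hard. Monte Carlo methods and moment relaxations have bounds exponential in the number $n$ of digits. Lairez, Mezzarobba and Safey El Din [LMS] obtain time quasi-linear in $n$ for a *fixed* set; see also [RW]. Their singly exponential bound in the dimension concerns the arithmetic cost of the algebraic subroutines, and assumes a conjecture of Dimca.

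### New results

**Theorem 1.** *There are an absolute constant $C$ and a deterministic algorithm with the following property. Let $S\subset\mathbb R^d$ and $f,g:S\to\mathbb R$. Suppose the sets*
$$S,\qquad \{(x,u):x\in S,\ u<f(x)\},\qquad \{(x,u):x\in S,\ u<g(x)\}$$
*are given by Boolean combinations of sign conditions on at most $q$ integer polynomials of degree at most $m$, where $m\ge2$. Let $L$ bound the bit length of this description, and suppose $|x|,|f|,|g|\le 2^L$ on $S$. Given these data, $n$, and a real number $\omega$ through its binary digits, the algorithm computes $I$ to within $2^{-n}$ in at most*
$$\Big((qm)^d\,\big(L+n+\log(2+|\omega|)\big)\Big)^{C}$$
*bit operations.*

Stationary points may be degenerate, non-isolated, nearly coalescing or on the boundary, and the boundary may be singular. The bound includes all precomputation and all rounding errors. Taking $n=K\log_2|\omega|$ gives error $|\omega|^{-K}$, for any fixed $K$, at polylogarithmic cost.

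**Corollary 2 (Filon quadrature).** *Fix $d$, and let $S\subset[-1,1]^d$ be as in Theorem 1.*

*(a) For $g$ as in Theorem 1, all Chebyshev moments $\int_S T_{\beta_1}(x_1)\cdots T_{\beta_d}(x_d)e^{i\omega g}dx$ with $\beta_i\le\nu$ can be computed to within $2^{-n}$ in time polynomial in $\nu,q,m,L,n$ and $\log(2+|\omega|)$.*

*(b) Fix also $S$ and a complex neighbourhood of the cube. Let $f,g$ be holomorphic and bounded by $1$ there, and real on the cube. Put $p=n+\log(2+|\omega|)$. Then $I$ can be computed to within $2^{-n}$ from $O(p^d)$ values of $f$ and $g$, each known to $O(p)$ bits, in $p^{O(1)}$ bit operations.*

**Corollary 3 (volumes).** *For $S$ as in Theorem 1, $\operatorname{vol}S$ can be computed to within $2^{-n}$ in $(qm)^{O(d)}(L+n)^{O(1)}$ bit operations.*

A bound polynomial in $d$ would imply P = NP. Indeed, the set of $x\in[-1,1]^d$ whose signs satisfy a Boolean formula has volume equal to the number of satisfying assignments.

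**Corollary 4 (scattering).** *Let $\omega\ge2$, and let $\Phi_\omega$ be the outgoing Helmholtz fundamental solution.*

*(a) Let $E,E'$ be segments in $\mathbb R^2$ or triangles in $\mathbb R^3$ with rational vertices; $E$ may also be a point. Let $Q(x,y)$ be a polynomial and $\ell(x,y)$ a linear form, both with rational coefficients. Then $\int_E\int_{E'}\Phi_\omega\,Q\,e^{i\omega\ell}$ can be computed to within $2^{-n}$ in time polynomial in the input length, $\deg Q$, $n$ and $\log\omega$.*

*(b) Fix a sound-soft screen in $\mathbb R^2$ consisting of finitely many disjoint closed intervals on the $x_1$-axis with rational endpoints. Fix a rational direction for the incident plane wave. The boundary density of the scattered wave can be computed to within $2^{-n}$ in $H^{-1/2}$ in $(n+\log\omega)^{O(1)}$ bit operations.*

In setting (b), Hewett, Langdon and Chandler-Wilde [HLC] proved a polylogarithmic bound on the number of degrees of freedom. Part (b) bounds the whole computation.

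These are complexity results. I have not optimised $C$ or implemented the algorithm, and the working precision grows polynomially with $n+\log(2+|\omega|)$.

### Method

As in [MIP], integration by parts gives recurrences between moments. Ours are moments on a sphere, and the recurrences close into a linear differential system (§2). The coefficients of this system can be as large as a power of $\omega$, so Grönwall's inequality only bounds the loss of digits by a power of $\omega$. In §3 we show that the loss is polylogarithmic. Section 4 gives the algorithm on the sphere, and §5 reduces Theorem 1 to that case.

Several ingredients are known. Deformation from a Fermat hypersurface goes back to Dwork, and is used algorithmically in [PT] and [Se]. Analytic continuation by Taylor steps follows [CC]. Deligne [De] used the Schwarz lemma for period maps to bound monodromy. The new ingredients are an effective comparison between the Hodge norm and the moment basis (Lemma 9), the resulting stability bound (Theorem 6), and the reduction in Proposition 12.

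## 2. The moment system

Fix $N,m\ge3$ and put $k=N-2$. Let $P$ be a form of degree $m$ in $x_0,\dots,x_{N-1}$, with rational coefficients whose numerators and denominators have at most $L$ bits. Put
$$G=\sum_i x_i^m,\qquad F_s=G-sP,\qquad X_s=\{F_s=0\}\subset\mathbb P^{N-1}(\mathbb C).$$

**Convention.** In §§2–4, $B$ denotes a quantity bounded by $(m^N+L)^C$ with $C$ absolute. Its value may increase from one occurrence to the next, which happens a bounded number of times. For example, $N!$ and $N^{Nm}$ are at most $2^B$.

Call $x^\alpha$ *reduced* if every $\alpha_i\le m-2$. Let $\mathcal A$ be the set of reduced exponents for which $j(\alpha)=(|\alpha|+N)/m$ is an integer. Then $j(\alpha)\le N-1$ and $r:=|\mathcal A|\le m^N$. Define
$$\Omega=\sum_i(-1)^ix_i\,dx_0\wedge\dots\widehat{dx_i}\dots\wedge dx_{N-1},\qquad \psi_\alpha(s)=\frac{x^\alpha\,\Omega}{F_s^{j(\alpha)}}\quad(\alpha\in\mathcal A).$$

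We use three results of Griffiths ([Gr]; [Vo, II, Ch. 6]) about a hypersurface $X=\{F=0\}$ of degree $m$.

**(G1)** For $j\ge2$ and forms $C_i$ of degree $(j-1)m-N+1$,
$$\Big(\sum_iC_i\,\partial_iF\Big)\frac{\Omega}{F^j}\equiv\frac1{j-1}\Big(\sum_i\partial_iC_i\Big)\frac{\Omega}{F^{j-1}}$$
modulo exact forms on $\mathbb P^{N-1}\setminus X$.

**(G2)** If $X$ is smooth, its primitive cohomology $H^k_{\rm prim}(X,\mathbb C)$ is spanned by the residues of the forms $A\Omega/F^j$, with $j\le N-1$ and $\deg A=jm-N$. The residue is defined by $\int_\gamma\operatorname{Res}\psi=\frac1{2\pi i}\int_{\operatorname{tube}(\gamma)}\psi$.

**(G3)** For $F=G$, the residues of the $\psi_\alpha(0)$ form a basis of this space.

**Lemma 5.** *In time $B$ one can compute $\Delta\in\mathbb Q[s]$ with $\Delta(0)=1$, and an $r\times r$ matrix $M(s)$ with $\Delta M$ polynomial, such that $\Delta$ and $\Delta M$ have degrees and coefficient bit sizes at most $B$. Whenever $\Delta(s)\ne0$:*

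*(a) $|\nabla F_s(x)|\ge|\Delta(s)|(2+|s|)^{-B}$ for all unit vectors $x\in\mathbb C^N$, so $X_s$ is smooth;*

*(b) the classes $e_\alpha(s)=\operatorname{Res}\psi_\alpha(s)$ form a basis of $H_s:=H^k_{\rm prim}(X_s,\mathbb C)$;*

*(c) $\partial_s\psi_\alpha\equiv\sum_\beta M_{\alpha\beta}\psi_\beta$ modulo exact forms.*

*Proof.* For $1\le j\le N$, let $V_j$ be the space of forms of degree $jm-N$, taken to be zero if this degree is negative. Its dimension is at most $\binom{Nm}{N}\le m^{2N}$.

Define an endomorphism $\Pi_j(s)$ of $V_j$ as follows. It fixes reduced monomials. It sends any other monomial $x^\beta$ to $x^\beta x_i^{1-m}\partial_iF_s/m$, where $i$ is least with $\beta_i\ge m-1$. Then $\Pi_j(s)$ is affine in $s$, and $\Pi_j(0)$ is the identity. Put $\Delta=\prod_j\det\Pi_j$.

For $A\in V_j$, the identity $A=\Pi_j(\Pi_j^{-1}A)$ writes $A$ as a combination of reduced monomials plus $\sum C_i\partial_iF_s$. By (G1), the second part can be replaced by an element of $V_{j-1}$. All monomials in $V_1$ are reduced. So at most $N$ steps express $A\Omega/F_s^j$ in terms of the $\psi_\beta$, with denominator $\Delta$.

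Applying this to $\partial_s\psi_\alpha=j(\alpha)Px^\alpha\Omega/F_s^{j(\alpha)+1}$ gives (c). The computation uses determinants, adjugates and $O(N)$ products of polynomial matrices of size at most $m^{2N}$, which gives the bounds on time and size. By (G2), the $e_\alpha(s)$ span $H_s$ when $X_s$ is smooth. Its dimension does not depend on $s$ and equals $r$ by (G3). Thus (b) follows from (a).

For (a), note that $V_N$ contains no reduced monomial. Hence
$$\Delta(s)\,x_i^{N(m-1)}=\sum_lC_{il}(s,x)\,\partial_lF_s,$$
where the $C_{il}$ are polynomials of degree at most $B$ in $s$, with coefficients at most $2^B$. Choose $i$ with $|x_i|\ge N^{-1/2}$. ∎

## 3. Stability

Let $Z$ be the zero set of $\Delta$, and put $\delta(s)=\min(1,\operatorname{dist}(s,Z))$.

**Theorem 6.** *Let $y$ solve $y'=My$ along a piecewise smooth path in $\mathbb C\setminus Z$ from $s_0$ to $s_1$, where $|s_0|,|s_1|\le5$. Then*
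$$|y(s_1)|\le\Big(\frac4{\delta(s_0)\delta(s_1)}\Big)^{B}\exp\Big(3r^{3/2}\int\frac{|ds|}{\delta(s)}\Big)\,|y(s_0)|.$$

The size of $M$ does not appear in the exponential.

We use the Hodge norm on $H_s$, given by $\|v\|^2=\sum_{a+b=k}\big|\int_{X_s}v^{a,b}\wedge\overline{v^{a,b}}\big|$, and the following facts. The first two are standard [Vo, I, Chs. 5–6].

**(H1)** $\|v\|$ is the $L^2$ norm of the harmonic representative of $v$ for the Fubini–Study metric. It is therefore at most the $L^2$ norm of any closed form representing $v$.

**(H2)** $\int_{X_s}u\wedge v=\langle u,Jv\rangle$ for an anti-unitary map $J$ of $H_s$.

**(H3)** The $H_s$ form a polarized variation of Hodge structure over $\mathbb C\setminus Z$. Its flat connection is $\nabla^h+\theta+\theta^*$, where $\nabla^h$ preserves the Hodge norm and $\theta$ is the Higgs field. For any polarized variation of rank $r$ on $0<|t|<1$,
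$$\|\theta_{\partial/\partial t}\|\le\frac{\frac12\sqrt{\binom{r+1}3}}{|t|\,\big|\log|t|\big|}.$$
This form of the Schwarz lemma is Simpson's "basic estimate", with the constant given by Sabbah and Schnell [SS].

To use (H3), we must compare the Hodge norm with the basis $e_\alpha$. Put $E(s)=(2+|s|)\max(1,|\Delta(s)|^{-1})$.

**Lemma 7.** *For $s\notin Z$, we have $\|e_\alpha(s)\|\le E(s)^B$.*

*Proof.* Write $F=F_s$, $X=X_s$ and $E=E(s)$. Let $Y=\{x\in\mathbb C^N:|x|=1,\ F(x)=0\}$, so that $X=Y/S^1$. Put
$$v(x)=\frac{\overline{\nabla F(x)}}{|\nabla F(x)|^2},\qquad T(x,z)=x+z\,v(x).$$
By Lemma 5(a), $v$ and its first derivatives are at most $E^B$ on $Y$. Since $dF(v)=1$, Taylor's formula gives $|F(T(x,z))-z|\le E^B|z|^2$ for $x\in Y$ and $|z|\le1$. So there is $\varepsilon\in[E^{-B},1]$ such that
$$|F(T(x,z))|\ge|z|/2\qquad(x\in Y,\ |z|\le\varepsilon).\tag{1}$$

For $|u|=1$ we have $T(ux,u^mz)=uT(x,z)$. Hence $T$ induces a map from the disc bundle $(Y\times\{|z|\le\varepsilon\})/S^1$ over $X$ to $\mathbb P^{N-1}$. Near the zero section this map is a tubular neighbourhood of $X$. By (1), only the zero section maps into $X$. The circles $|z|=\varepsilon$ therefore give tubes homotopic, in the complement of $X$, to arbitrarily thin ones.

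It follows that $e_\alpha(s)$ is represented by the closed $k$-form $\chi$ obtained by integrating $T^*\psi_\alpha/2\pi i$ over these circles. On unit tangent vectors $\xi_1,\dots,\xi_k$ of $X$, lifted horizontally to $Y$,
$$\chi(\xi_1,\dots,\xi_k)=\pm\frac1{2\pi i}\int_0^{2\pi}\psi_\alpha\big(\partial_\phi T,\,d_xT\,\xi_1,\dots,d_xT\,\xi_k\big)\,d\phi,\qquad z=\varepsilon e^{i\phi}.$$
Here $T$, its first derivatives and $1/F(T)$ are all at most $E^B$. So $|\chi|\le E^B$ pointwise. Since $\operatorname{vol}X=m\pi^k/k!$, the lemma follows from (H1). ∎

**Lemma 8.** *The classes $e_\alpha(0)$ are orthogonal, and $\|e_\alpha(0)\|\ge2^{-B}$.*

*Proof.* Write $e_\alpha=e_\alpha(0)$. Let $\mu_m^{N-1}$ act by multiplying $x_1,\dots,x_{N-1}$ by $m$-th roots of unity. It acts on $X_0$ by holomorphic isometries. The class $e_\alpha$ is an eigenvector with character $\chi_\alpha(u)=\prod_{i\ge1}u_i^{\alpha_i+1}$. These characters are distinct and nontrivial, while non-primitive classes coming from $\mathbb P^{N-1}$ are invariant. So $e_\alpha$ spans its eigenspace in $H^k(X_0,\mathbb C)$. Hence the $e_\alpha$ are orthogonal, and each has pure Hodge type.

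Let $\zeta=e^{2\pi i/m}$, and let $t_i$ multiply $x_i$ by $\zeta$. For $c>0$, Pham's cycle on $\sum_{i\ge1}x_i^m=c$ is $\gamma_c=\prod_{i\ge1}(1-t_i)\sigma_c$, where $\sigma_c$ is the simplex on which all $x_i\ge0$. Continuing by scaling to $c=-1$ gives a cycle $\gamma$ in the chart $x_0=1$ of $X_0$. Pham's intersection formula ([Ph]; [Lo, §2]) gives
$$|\gamma\cdot u\gamma|\le2\qquad(u\in\mu_m^{N-1}).\tag{2}$$

Put $a_i=(\alpha_i+1)/m$, $j=j(\alpha)$ and $a=\sum_{i\ge1}a_i=j-a_0$. Dirichlet's integral gives
$$\int_{\gamma_c}\operatorname{Res}\frac{x^\alpha\,dx}{\sum_{i\ge1} x_i^m-c}=\pm\frac{m^{1-N}c^{a-1}}{\Gamma(a)}\prod_{i\ge1}(1-\zeta^{\alpha_i+1})\Gamma(a_i).$$
Differentiating $j-1$ times in $c$ and setting $c=-1$, we get
$$\Big|\int_\gamma e_\alpha\Big|=\frac{m^{1-N}\prod_{i\ge1}|1-\zeta^{\alpha_i+1}|\,\Gamma(a_i)}{(j-1)!\,\Gamma(1-a_0)}\ge2^{-B}.$$
The inequality uses $|1-\zeta^{\alpha_i+1}|\ge4/m$, and $1\le\Gamma\le m$ on $[1/m,1]$.

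The $\bar\chi_\alpha$-component of the Poincaré dual of $\gamma$ equals $b\,\bar e_\alpha$ for some $b\in\mathbb C$. Only this component pairs with $e_\alpha$, so $|\int_\gamma e_\alpha|=|b|\,\|e_\alpha\|^2$. The component is an average of unimodular multiples of the duals of the cycles $u\gamma$. Pairing it with its conjugate and using (2) gives $|b|^2\|e_\alpha\|^2\le2$. Therefore $|\int_\gamma e_\alpha|\le\sqrt2\,\|e_\alpha\|$. ∎

**Lemma 9.** *For $|s|\le5$ and $s\notin Z$, the eigenvalues of the Gram matrix $\mathcal G(s)=(\langle e_\alpha(s),e_\beta(s)\rangle)$ lie between $(\delta(s)/2)^B$ and $(2/\delta(s))^B$.*

*Proof.* For $\zeta\in Z$ and $|s|\le5$,
$$|1-s/\zeta|\ge\frac{|\zeta-s|}{|\zeta-s|+5}\ge\frac{\delta(s)}6.$$
So every polynomial $R$ whose zeros all lie in $Z$ satisfies
$$|R(s)|\ge|R(0)|\,(\delta(s)/6)^{\deg R}.\tag{3}$$
Taking $R=\Delta$ gives $E(s)\le(2/\delta(s))^B$. The upper bound now follows from Lemma 7.

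For the lower bound, put $w(s)=\det\big(\int_{X_s}e_\alpha\wedge e_\beta\big)$. This is a single-valued holomorphic function on $\mathbb C\setminus Z$. By (H2), the matrix of the pairing in an orthonormal basis is unitary. Hence
$$|w(s)|=\det\mathcal G(s)>0 .$$
Hadamard's inequality and Lemma 7 give $|w|\le E^{b}$ on all of $\mathbb C\setminus Z$, for some integer $b\le B$. Therefore $R=\Delta^bw$ satisfies $|R(s)|\le(2+|s|)^B$. By the theorems of Riemann and Liouville, $R$ is a polynomial of degree at most $B$.

The zeros of $R$ lie in $Z$, and $|R(0)|\ge2^{-B}$ by Lemma 8. Also $|\Delta|\le2^B$ on $|s|\le5$. So (3) gives $\det\mathcal G(s)\ge(\delta(s)/2)^B$. Dividing by the upper bound for the other $r-1$ eigenvalues bounds the smallest one. ∎

*Proof of Theorem 6.* Let $v$ be a flat section of $H$ along the path. By Lemma 5(c), the functions $y_\alpha=\int_{X_s}e_\alpha\wedge v=\langle e_\alpha,Jv\rangle$ solve $y'=My$. These solutions form a space of dimension $r$, so every solution has this form. By Lemma 9, $|y(s)|$ and $\|v\|_s$ agree at each endpoint up to a factor $(2/\delta(s))^B$.

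For $s\notin Z$, apply (H3) on the punctured disc with radius $\delta(s)/2$ and centre $s-\delta(s)/(2e)$. This disc misses $Z$, and $s$ corresponds to $t=1/e$. We obtain
$$\|\theta_{\partial/\partial s}\|\le\frac{e}{\sqrt6}\,\frac{r^{3/2}}{\delta(s)}.$$
Since $v$ is flat and $\nabla^h$ preserves the norm,
$$\big|d\log\|v\|\big|\le2\,\|\theta_{\partial/\partial s}\|\,|ds|\le3r^{3/2}\frac{|ds|}{\delta(s)}.$$
Integrating along the path proves the theorem. ∎

## 4. The algorithm on the sphere

**Proposition 10.** *Let $m$ be even, and suppose $G\le P\le2G$ on $\mathbb R^N$. Let $\alpha\in\mathcal A$ and $j=j(\alpha)$. Let $\lambda\in\mathbb Q(i)\setminus\{0\}$ have bit size at most $L$, with $\operatorname{Re}\lambda\ge0$. Then*
$$\mathcal J=\int_{S^{N-1}}\frac{x^\alpha}{G^{j}}\,e^{-\lambda(P/G-1)}\,d\sigma$$
*can be computed to within $2^{-n}$ in $(m^N+L+n)^{O(1)}$ bit operations.*

*Proof.* Consider the moments
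$$y_\beta(s)=\int_{S^{N-1}}x^\beta F_s^{-j(\beta)}d\sigma\qquad(\beta\in\mathcal A).$$
They are holomorphic on $\mathbb C\setminus[\frac12,1]$. The form $\Omega$ restricts to $d\sigma$ on the real unit sphere. So Lemma 5(c) and Stokes' theorem give $y'=My$ away from $Z$.

Evaluating $\int_{\mathbb R^N}x^\beta e^{-G}dx$ in polar coordinates gives
$$y_\beta(0)=\frac{m}{\Gamma(j(\beta))}\prod_i\frac2m\,\Gamma\Big(\frac{\beta_i+1}m\Big)\tag{4}$$
if all $\beta_i$ are even, and $y_\beta(0)=0$ otherwise. These numbers are at most $2^B$ and can be approximated in polynomial time. The points of $Z$ can also be approximated in polynomial time [Pa], and all choices below are made from such approximations. Put $\kappa=|Z|+1\le B$.

**Step 1: a contour.** Let $\mathcal C$ be the boundary of the rectangle $[1-\tau,2+\tau]+i[-\tau,\tau]$, where $0<\tau\le\tau_0=2^{-L-3}$. Since $1\le P/G\le2$, Cauchy's formula gives
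$$\mathcal J=\frac{(j-1)!}{2\pi i\,(-\lambda)^{j-1}}\oint_{\mathcal C}e^{-\lambda(t-1)}\varphi(t)\,dt,\qquad\varphi(t)=t^{-j}y_\alpha(1/t).\tag{5}$$
The prefactor is at most $2^B$, and $|e^{-\lambda(t-1)}|\le2$ on $\mathcal C$.

The $\kappa$ contours with $\tau=l\tau_0/\kappa$, $1\le l\le\kappa$, are at mutual distance at least $\tau_0/\kappa$. So we can find one at distance at least $\tau_0/(4\kappa)$ from $Z^{-1}=\{1/\zeta:\zeta\in Z\}$. Inversion is bi-Lipschitz on $\frac12\le|t|\le4$. Thus on $\mathcal C$ the quantities $\delta(1/t)$ and $\min(1,\operatorname{dist}(t,Z^{-1}))$ agree up to an absolute factor. In particular, $\delta(1/t)\ge2^{-B}$ on $\mathcal C$.

**Step 2: paths.** Let $t\in\mathcal C\cap\mathbb Q(i)$ and $s_*=1/t$. Cauchy's root bound gives $\delta(0)\ge2^{-B}$. Consider the $2\kappa$ polygonal paths
$$0\to \frac l{2\kappa}\pm3i\to s_*,\qquad 1\le l\le2\kappa,$$
using the sign of $\operatorname{Im}s_*$, or either sign if $s_*$ is real. They lie in $|s|\le4$ and avoid $[\frac12,1]$.

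The segments leaving $0$ make mutual angles at least $c_0/\kappa$, with $c_0>0$ absolute. So do the segments arriving at $s_*$. Each point of $Z$ is at distance at least $2^{-B}$ from $0$ and from $s_*$. After increasing $B$, it is therefore within $2^{-B}$ of at most one segment in each family. So we can find a path on which $\delta\ge2^{-B}$.

Fix a small absolute constant $c>0$. Bisect each segment repeatedly until every piece has length at most $c\,\delta(\text{midpoint})$. It suffices to test this with a lower estimate for $\delta$ that is correct within a factor $2$. A piece of length $h<c/2$ is then bisected only if its midpoint is within $2h/c$ of $Z$. So $O(\kappa)$ pieces are bisected at each level, and there are at most $B$ levels. There are thus at most $B$ pieces, and $\int|ds|/\delta\le B$ along the path.

**Step 3: evaluating $\varphi$.** Let $s_l$ be the initial point of a piece, and let $Y_l$ be the fundamental matrix with $Y_l(s_l)=\mathrm{Id}$. By Theorem 6,
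$$\|Y_l(s)\|\le2^B\qquad\text{for }|s-s_l|\le\delta(s_l)/2.\tag{6}$$
The next point $s_{l+1}$ is within $\delta(s_l)/4$ of $s_l$. So $p$ Taylor terms give $Y_l(s_{l+1})$ with error at most $2^{B-p}$.

These terms can be computed exactly in polynomial time. After shifting and clearing denominators, the equation reads $a(z)Y'=A(z)Y$ over $\mathbb Z[i]$, with $a(0)\neq0$. The resulting recurrence shows that $a(0)^p\,p!$ times the $p$-th coefficient is a matrix over $\mathbb Z[i]$. Its bit size is polynomial in $p$, $B$ and the size of $s_l$.

Now multiply these matrices and apply the product to $y(0)$. There are at most $B$ factors, each of norm at most $2^B$. Hence $|y(s_*)|\le2^B$, and the total error is at most $2^{B-p}$. So $\varphi(t)$ can be computed in time polynomial in $B$, the size of $t$ and the number of digits required.

**Step 4: Filon's rule.** Subdivide the four sides of $\mathcal C$ as in Step 2, with $Z^{-1}$ in place of $Z$. This gives at most $B$ pieces. Consider a piece with centre $t_0$ and half-length $h$. If $c$ is small enough, inversion maps the disc $|t-t_0|\le10h$ into the disc $|s-1/t_0|\le\delta(1/t_0)/2$.

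Continue $y$ to the latter disc as a solution of $y'=My$. The continuation may cross $[\frac12,1]$, but by uniqueness it agrees with $y$ along the image of the piece. By Step 3 and Theorem 6, the restriction of $\varphi$ to the piece extends holomorphically to $|t-t_0|\le10h$, with bound $2^B$.

Interpolate $\varphi$ at $p$ equally spaced points of the piece. By Hermite's remainder formula, the error is at most $2^B(2/9)^p$. The Lebesgue constant is at most $2^p$. So $p=O(B+n)$ values, each computed to $O(B+n)$ bits by Step 3, suffice for (5).

For the interpolant $R$, an antiderivative of $R(t)e^{-\lambda(t-1)}$ is
$$-e^{-\lambda(t-1)}\sum_{l\ge0}\lambda^{-l-1}R^{(l)}(t).$$
It remains to evaluate $e^z$ with $\operatorname{Re}z\le1$ and $|z|\le2^B$. This takes polynomial time: reduce $\operatorname{Im}z$ modulo $2\pi$, and return $0$ if $e^{\operatorname{Re}z}$ is below the required accuracy. ∎

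## 5. Proof of Theorem 1

**Lemma 11.** *Let $b\in\mathbb Z[x_1,\dots,x_d]$ be nonzero, of degree at most $m$. For $0<\varepsilon\le1$,*
$$\operatorname{vol}\{x\in[-2,2]^d:|b(x)|<\varepsilon\}\le4^d\,md\,\varepsilon^{1/(md)}.$$

*Proof.* Put $b_d=b$, and let $b_{i-1}$ be the leading coefficient of $b_i$ in $x_i$. Then $b_0$ is a nonzero integer. So $|b(x)|<\varepsilon$ forces $|b_i(x)|<\varepsilon^{1/d}|b_{i-1}(x)|$ for some $i$. With $x_1,\dots,x_{i-1}$ fixed, this puts $x_i$ within $\varepsilon^{1/(md)}$ of one of at most $m$ complex roots. Now apply Fubini's theorem and sum over $i$. ∎

Large coefficients cost only their logarithm in Proposition 10. We use this to encode the domain by a very steep penalty in the exponent.

**Proposition 12.** *Let $d$ be odd and $m\ge2$. Let $b\in\mathbb Z[x_1,\dots,x_d]$ be nonzero, of degree at most $m$. Let $\omega\in\mathbb Q$ and the coefficients of $b$ have at most $L$ bits. Then*
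$$U=\int_{|x|<1,\ b(x)>0}e^{i\omega x_1}dx$$
*can be computed to within $2^{-n}$ in $(m^d+L+n)^{O(1)}$ bit operations.*

*Proof.* In this proof $B$ stands for $(m^d+L+n)^{O(1)}$. Put $\eta=2^{-n-d-4}$, $\lambda=\eta-i\omega$ and $c(x)=1-|x|^2$. Replacing $e^{i\omega x_1}$ by $e^{-\lambda x_1}$ changes $U$ by at most $2^{d+1}\eta=2^{-n-3}$. Call the new integral $U_1$. We will choose three powers of two, $K$, $t_1$ and $R$, in that order, each at most $2^B$.

**Step 1: removing the domain.** Let $N=d+5$, which is even. For $\xi=(x,y,z)\in\mathbb R^d\times\mathbb R^2\times\mathbb R^2=\mathbb R^{N-1}$, put
$$\Psi=(|y|^2-b(x))^2+(|z|^2-c(x))^2,\qquad h=3+x_1+K^2\Psi .$$
If $|x|\ge2$, then $|z|^2-c\ge|x|$. So $|x_1|\le2+\Psi/2$ everywhere, and $h\ge1+\Psi/2$ for $K\ge1$. If $h(\xi)\le t$, it follows that $|x|^2+|z|^2\le3t$ and $|y|^2\le|b(x)|+\sqrt{2t}$. Hence
$$h\ge1,\qquad h(\xi)\le t\ \Longrightarrow\ |\xi|\le2^Bt^m.\tag{7}$$

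Let $\Theta(a)=\sqrt{\lambda/\pi}\int_{-a}^\infty e^{-\lambda v^2}dv$. Polar coordinates in $y$ and in $z$ give
$$U_2:=\int_{\mathbb R^d}e^{-\lambda x_1}\Theta(Kb)\,\Theta(Kc)\,dx=\frac{\lambda K^2e^{3\lambda}}{\pi^3}\int_{\mathbb R^{N-1}}e^{-\lambda h}d\xi.\tag{8}$$
With $A=\sqrt{|\lambda|/\eta}\in[1,2^B]$, we have $|\Theta(a)-1_{a>0}|\le\frac12Ae^{-\eta a^2}$ and $|\Theta|\le2A$. Thus
$$\big|\Theta(Kb)\Theta(Kc)-1_{b>0}1_{c>0}\big|\le A^2\big(e^{-\eta K^2c^2}+1_{c>0}\,e^{-\eta K^2b^2}\big).$$
On $[-2,2]^d$, apply Lemma 11 to $b$ and to $c$ with $\varepsilon=K^{-1/2}$. Outside this cube, $e^{\eta|x|-\eta K^2c^2}\le e^{-\eta K^2|x|^2/2}$. We obtain
$$|U_2-U_1|\le A^2\Big(4^{d+1}\big(md\,K^{-1/(2md)}+e^{-\eta K}\big)+\Big(\frac{2\pi}{\eta K^2}\Big)^{d/2}\Big).$$
This is at most $2^{-n-3}$ for a suitable $K\le2^B$. By (8), it remains to compute $\int e^{-\lambda h}d\xi$ to within some prescribed $\varepsilon_1\ge2^{-B}$.

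**Step 2: passing to the sphere.** We apply Proposition 10 in degree $2m\ge\deg h$, with variables $X=(X_0,X')\in\mathbb R^N$. Put
$$G=\sum_iX_i^{2m},\qquad P_0=X_0^{2m}\,h(RX'/X_0)+R\sum_{i\ge1}X_i^{2m}.$$
Then $0\le P_0\le TG$ on $\mathbb R^N$, where $T$ is the sum of the absolute values of the coefficients of $P_0$.

Let $j=\lceil N/(2m)\rceil$ and $a=2mj-N$. Since $a$ is even and less than $2m$, the monomial $X_0^a$ is reduced. Proposition 10, applied with $P=G+P_0/T$ and with $\lambda T$ in place of $\lambda$, computes
$$\mathcal J=\int_{S^{N-1}}X_0^a\,G^{-j}e^{-\lambda P_0/G}\,d\sigma .$$
Since $(2m)^N\le m^{O(d)}$, obtaining $B$ bits takes time $B$, provided $R\le2^B$.

The integrand is even and homogeneous of degree $-N$. Project centrally to $X_0=1$ and set $\xi=RX'$. This gives
$$\tfrac12R^{N-1}\mathcal J=\int W^{-j}e^{-\lambda\tilde h}d\xi,\qquad W=1+\sum_i(\xi_i/R)^{2m},\qquad\tilde h=\frac{h+R(W-1)}W .$$
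We show that this integral is within $\varepsilon_1/2$ of $\int e^{-\lambda h}d\xi$.

By (7), $\operatorname{vol}\{h\le t\}\le2^Bt^{mN}$. So we can choose $t_1\le2^B$ with
$$\int_{h>t_1}e^{-\eta h}d\xi\le\sum_{l\ge t_1}2^B(l+1)^{mN}e^{-\eta l}\le\varepsilon_1/8 .$$
The function $\tilde h$ is a convex combination of $h$ and $R$, so $|e^{-\lambda\tilde h}|\le e^{-\eta h}+e^{-\eta R}$. By (4), $\int W^{-j}d\xi\le2^BR^{N-1}$. The region $h>t_1$ therefore contributes at most
$$\varepsilon_1/4+2^BR^{N-1}e^{-\eta R}$$
to the difference of the two integrals.

Now let $h\le t_1\le R$. By (7), $W-1\le2^BR^{-2m}$. Also $|\tilde h-h|\le R(W-1)$. Hence
$$|W^{-j}e^{-\lambda\tilde h}-e^{-\lambda h}|\le(j+|\lambda|R)(W-1).$$
This region has volume at most $2^B$, so it contributes at most $2^BR^{-3}$.

The bounds $B$ in these estimates do not depend on $R$. A suitable $R\le2^B$ makes the total at most $\varepsilon_1/2$, and computing $\mathcal J$ to within $\varepsilon_1R^{1-N}$ completes the proof. ∎

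*Proof of Theorem 1.* Since $|\partial_\omega I|\le2^{O(dL)}$, we may round $\omega$ to $O(n+dL)$ binary places.

**Reduction to a linear phase.** Put $T=2^L$ and
$$S_\pm=\{(v,x):x\in S,\ 0<v<\pm f(x)\},\qquad S'_\pm=\{(u,v,x):(v,x)\in S_\pm,\ -T<u<g(x)\}.$$
Up to null sets, the input describes these sets using $O(q)$ polynomials of degree at most $m$. The identity $e^{i\omega g}=e^{-i\omega T}+i\omega\int_{-T}^ge^{i\omega u}du$ gives
$$I=\sum_\pm\pm\Big(e^{-i\omega T}\operatorname{vol}S_\pm+i\omega\int_{S'_\pm}e^{i\omega u}\,du\,dv\,dx\Big).$$
So it suffices to treat $\int_Se^{i\omega x_1}dx$, including the case $\omega=0$. Replacing $S$ by $S\times[0,1]$ if necessary, we may take the dimension to be odd. After scaling by a power of two, $S$ lies in the open unit ball. The dimension has grown by at most $3$, so the form of the claimed bound is unchanged.

**Reduction to one inequality.** We use the linear algebra of Ben-Or, Kozen and Reif [BKR]. Let $b_1,\dots,b_q$ be the nonzero polynomials in the description of $S$. Let $\Sigma\subset\{\pm1\}^q$ be the set of strict sign vectors that they attain. Then $|\Sigma|\le(qm)^{O(d)}$, and $\Sigma$ can be listed in $(qm)^{O(d)}L^{O(1)}$ bit operations [BPR, Ch. 13].

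The functions $\sigma\mapsto\prod_{i\in D}\sigma_i$, for $D\subset\{1,\dots,q\}$, span $\mathbb Q^\Sigma$. We find a basis among them in $q$ rounds, starting from the constant function. In round $i$, adjoin the products of the current basis with $\sigma_i$, and extract a basis of the span.

Expanding the truth value of the formula for $S$ in this basis gives
$$1_S=\sum_Dc_D\,\big(1_{b_D>0}-1_{-b_D>0}\big)\quad\text{almost everywhere},\qquad b_D=\prod_{i\in D}b_i .$$
There are at most $|\Sigma|$ terms. By Cramer's rule, the rationals $c_D$ have bit size $|\Sigma|^{O(1)}$. Each $b_D$ has degree at most $qm$. Multiply by $e^{i\omega x_1}$, integrate over the unit ball, and apply Proposition 12 to each term. ∎

## 6. Proofs of the corollaries

Corollaries 2(a) and 3 are special cases of Theorem 1.

*Proof of Corollary 2(b).* Tensor Chebyshev interpolation converges geometrically for such $f$ and $g$. Interpolating with degree $O(p)$ in each variable and rounding to $O(p)$ bits gives rational polynomials $\tilde f,\tilde g$ with uniform errors below $2^{-n-d-2}/(1+|\omega|)$. We have
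$$|fe^{i\omega g}-\tilde fe^{i\omega\tilde g}|\le|f-\tilde f|+|\omega|\,|g-\tilde g|,$$
so it suffices to apply Theorem 1 to $\tilde f$ and $\tilde g$. ∎

*Proof of Corollary 4(a).* In three dimensions, $\Phi_\omega=e^{i\omega\rho}/(4\pi\rho)$ with $\rho^2=|x-y|^2$. In two dimensions,
$$\Phi_\omega=\frac i4H_0^{(1)}(\omega|x-y|)=\int_{\mathbb R}\frac{e^{i\omega\rho}}{4\pi\rho}\,dz,\qquad\rho^2=|x-y|^2+z^2.$$
Since $dz/\rho=d\rho/z$, one integration by parts shows that $|z|>1/\varepsilon$ contributes $O(\varepsilon)$.

In both cases, for fixed $x$ we now integrate over part of a plane in $\mathbb R^3$. The integral of $1/\rho$ over the part of a plane where $\rho<\varepsilon$ is at most $2\pi\varepsilon$. So we may discard the regions $\rho<\varepsilon$ and $|z|>1/\varepsilon$, with $\log(1/\varepsilon)$ polynomially bounded.

Parametrize $E$ and $E'$ affinely. Up to a constant Jacobian and the factor $1/4\pi$, what remains is an integral in dimension at most $4$, with bounded amplitude $Q/\rho$ and phase $\rho+\ell$. The conditions $u<Q/\rho$ and $u<\rho+\ell$ depend only on the signs of the polynomials
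$$u,\quad Q,\quad u^2\rho^2-Q^2,\quad u-\ell,\quad(u-\ell)^2-\rho^2 .$$
So Theorem 1 applies. ∎

*Proof of Corollary 4(b).* We use the following results of [HLC, §§3–4]. The density $\phi$ solves the single-layer equation whose right side is the incident wave. The associated form is bounded and coercive on $\tilde H^{-1/2}$, with constants $\omega^{O(1)}$ and $\omega^{-O(1)}$. On each interval $(a,b)$ of the screen,
$$\phi(s)=\phi_0(s)+v_+(s-a)e^{i\omega s}+v_-(b-s)e^{-i\omega s}.$$
Here $\phi_0$ is an explicit constant multiple of the incident wave. The $v_\pm$ are holomorphic in $\operatorname{Re}s>0$, with $|v_\pm(s)|\le\omega^{O(1)}|s|^{-1/2}$.

Grade each interval dyadically towards both ends, with $p$ levels. Let $V$ be the space of functions that equal $A_+e^{i\omega s}+A_-e^{-i\omega s}$ on each element, with $A_\pm$ polynomials of degree at most $p$. Approximate $\phi-\phi_0$ by zero on the end elements, and use Taylor polynomials of $v_\pm$ on the others. The error is at most $\omega^{O(1)}2^{-p/6}$ in $L^{3/2}$, and hence in $H^{-1/2}$. By Céa's lemma, the Galerkin approximation to $\phi-\phi_0$ in $V$ has error at most $2^{-n-1}$ when $p$ is a suitable multiple of $n+\log\omega$.

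It remains to bound the conditioning. Write $\Lambda$ for any quantity of size $2^{p^{O(1)}}$, and $|A|$ for the norm of the coefficient vector of a polynomial $A$. Let $u\in V$, and consider an element $[s_0,s_1]$. The operator $\mathcal D=(d/ds+i\omega)^{p+1}$ maps $u$ there to $\tilde Ae^{i\omega s}$, where $\tilde A=(d/ds+2i\omega)^{p+1}A_+$. Let $w=((s-s_0)(s_1-s))^{p+2}$ on the element, and $w=0$ elsewhere. Then
$$\Lambda^{-1}|\tilde A|^2\le\int w|\tilde A(s)|^2ds=\Big|\int u\,\overline{\mathcal D(w\tilde Ae^{i\omega s})}\,ds\Big|\le\Lambda\,\|u\|_{H^{-1/2}}\,|\tilde A| .$$
The first inequality holds because the Gram matrix of the monomials for the weight $w$ is positive definite and rational, of polynomial bit size. The last uses the $H^1$ norm of the test function.

On polynomials of degree at most $p$, the inverse of $(d/ds+2i\omega)^{p+1}$ has norm at most $\Lambda$. So $|A_+|\le\Lambda\|u\|_{H^{-1/2}}$, and likewise for $A_-$. By coercivity, the inverse of the Galerkin matrix in the monomial basis has norm at most $\Lambda$.

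It therefore suffices to know this matrix, of order $O(p^2)$, and the right side to $p^{O(1)}$ bits. Their entries are integrals as in part (a), or elementary integrals. Solving the rounded system exactly takes polynomial time. ∎
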